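\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,fullpage}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Bs}{\operatorname{Bs}}
\newcommand{\GL}{\operatorname{GL}}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{fact}[lemma]{Fact}
\theoremstyle{definition}
\newtheorem{notation}[lemma]{Notation}

\begin{document}

\title[Forms of small height and a Vojta-type inequality]{Forms of small height and a Vojta-type inequality for very general hypersurfaces}
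\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the forms of small height that vanish at the generic point of a curve, and apply them to genus bounds. Fix $A$, let $n$ be sufficiently large, and let $X\subset\PP^n$ be a very general hypersurface of degree $d$ with $n+2\le d\le 1.96n$. We show the following.
\begin{itemize}
\item Every curve $C$ not contained in a certain proper closed subset $Z\subset X$ satisfies $2g(C)-2\ge K_X\cdot C-n^{-A}\deg C$.
\item If $d\ge n+n^{1/3}$, then $Z$ is the union of the rational curves on $X$.
\item If $d\ge\frac{3n-1}{2}$, then $Z$ is the union of the lines on $X$.
\end{itemize}
In particular, the constant $1$ in the genus bound of Coskun and Riedl can be replaced by $d-n-1-n^{-A}$ in this range.
\end{abstract}

\maketitle

\section{Introduction}

The conjectures of Lang and Vojta predict that, on a complex variety $X$ of general type, the geometric genus $g(C)$ of a curve bounds its degree, provided the curve is not contained in a certain proper closed subset. If $C$ is a general member of a family covering $X$, then adjunction gives
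\begin{equation}\label{eq-adj}
2g(C)-2\ge K_X\cdot C.
\end{equation}
For curves of bounded gonality, Vojta's conjecture \cite{Vojta} extends \eqref{eq-adj} to all curves outside a proper closed subset, up to an error $\epsilon\deg C+O(1)$. Without the bound on the gonality this is false. Autissier, Chambert-Loir and Gasbarri \cite{ACG} showed that one can lose a factor $\dim X$. In this paper we prove \eqref{eq-adj}, with a very small error and no condition on the gonality, for very general hypersurfaces of large dimension.

Let $X\subset\PP^n$ be a very general hypersurface of degree $d\ge n+2$, so that $K_X\cdot C=(d-n-1)\deg C$. Clemens \cite{Clemens} proved that $2g(C)-2\ge(d-2n+1)\deg C$. His method was developed by Ein \cite{Ein}, Voisin \cite{Voisin}, Pacienza \cite{Pacienza} and Clemens and Ran \cite{ClemensRan}. The classification of the pairs $(n,d)$ for which $X$ is algebraically hyperbolic was completed by Lou and Zhao \cite{LZ}. For $d\le 2n-3$, the union $Z_L$ of the lines on $X$ is nonempty and has to be excluded. Coskun and Riedl \cite{CR} proved that if $d\ge\frac{3n+2}{2}$, then $2g(C)-2\ge\deg C$ for all $C\not\subset Z_L$. Abe \cite{Abe} described the subvarieties of geometric genus zero for $d\ge\frac{7n+17}{6}$.

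Very recently, proofs of conjectures of Vojta and Bombieri--Lang for arbitrary varieties have been announced. We know them only through the accounts in \cite{GHX1,GHX2} and do not use them. By \cite{ACG}, a bound of the following strength cannot hold for all varieties of general type.

\medskip
\noindent{\bf Theorem \ref{thm-main}.}
{\it For every positive integer $A$ there is an $n_0$ with the following property. Let $n\ge n_0$ and let $X\subset\PP^n$ be a very general hypersurface of degree $d\ge n+2$. Let $Z$ be the closure of the union of the curves $\Gamma\subset X$ with $\deg\Gamma\le n^{A+2}$ and $2g(\Gamma)-2\le\frac15\deg\Gamma$. Then $Z\ne X$, and every integral curve $C\subset X$ not contained in $Z$ satisfies
$$2g(C)-2\ \ge\ \min\{d-n-1-n^{-A},\ 0.49d\}\,\deg C.$$
If $d\ge n+n^{1/3}$, then $Z$ is the union of the rational curves on $X$. If $d\ge\frac{3n-1}{2}$, then $Z=Z_L$.}
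\medskip

The set $Z$ cannot be made smaller, since the curves that define it violate the inequality. For $d\le1.96n$ the minimum is attained by the first term, which gives the following.

\medskip
\noindent{\bf Corollary \ref{cor-vojta}.}
{\it Let $n\ge n_0$ and $n+2\le d\le1.96n$. Every integral curve $C\not\subset Z$ satisfies $2g(C)-2\ge(1-n^{-A})K_X\cdot C$. If moreover $\deg C<n^A$, then $2g(C)-2\ge K_X\cdot C$.}
\medskip

Thus at the threshold of Coskun and Riedl the constant $1$ becomes about $n/2$, and their inequality persists down to $d=n+2$ up to the error $n^{-A}$. The statement one would most like is \eqref{eq-adj} itself, for all $d\ge n+2$ and all curves outside the union of the rational curves. We fall short of it in four ways: $n$ must be large, the error $n^{-A}$ remains, the constant is capped at $0.49d$, and for $d<n+n^{1/3}$ we do not show that $Z$ is swept out by rational curves.

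As in \cite{Clemens,Ein,Voisin}, we deform $C$ together with $X$. We view $C$ as a point $x$ of $\PP^n$ over the function field $\CC(C)$; heights over a function field also play a central role in \cite{GHX1}. The main object is the base locus of the forms of low degree and small height that vanish at $x$. Differentiating such forms along the deformation gives a contribution to the genus, and forms in disjoint sets of variables contribute independently. When the genus is small, this shows first that $x$ is not an isolated point of the base locus, and then that the base locus is a curve near $x$. The height of this curve is so small that B\'ezout's theorem places it inside $X$.

\subsection*{Organization of the paper} Section \ref{sec-prelim} sets up slopes, heights and deformations. Section \ref{sec-base} bounds the components of a base locus. Section \ref{sec-var} contains the two differentiation arguments. In \S\ref{sec-curve} we construct the auxiliary curve, and in \S\ref{sec-app} we deduce the genus bound.

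\section{Preliminaries}\label{sec-prelim}

\subsection{Slopes} Let $C$ be a smooth projective curve, $x:C\to\PP^n$ a nonconstant map, and $K=\CC(C)$. We write $\OO(1)$ for $x^*\OO(1)$. For a coherent sheaf or divisor $E$ on $C$, put $\delta(E)=\deg E/\deg\OO(1)$. Slopes are computed with $\delta$, and the \emph{slopes} of a bundle are those of its Harder--Narasimhan filtration. They do not change when $C$ is replaced by a finite cover. For a vector bundle $E$ and $\theta>0$, let $E^{>\theta}$ be the step of the filtration with slopes greater than $\theta$, and put
$$\psi_\theta(E)=\max_{S\subset E}\big(\delta(S)-\theta\rk S\big).$$
The maximum is attained at $E^{>\theta}$. The number $\psi_\theta(E)$ is nonnegative, is nonincreasing in $\theta$, and vanishes for subsheaves of trivial bundles.

\begin{fact}\label{fact-psi}
\begin{enumerate}
\item If $E'\subset E$ has torsion quotient, then $\psi_\theta(E)\le\psi_\theta(E')+\delta(E/E')$.
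\item For any map $\phi:E\to E'$ we have $\psi_\theta(E)\le\psi_\theta(\ker\phi)+\psi_\theta(E')$.
\item For subsheaves $E_a\subset E$ we have $\psi_\theta(E)-\psi_\theta(\bigcap E_a)\le\sum_a\big(\psi_\theta(E)-\psi_\theta(E_a)\big)$.
\end{enumerate}
\end{fact}
The first two parts are immediate. The third follows by induction from (2), applied to $E_1\oplus E_2\to E$.

A bundle with positive slopes is ample \cite{Hartshorne}, and an ample bundle on a curve becomes globally generated on a finite cover \cite{CF,BP}. This gives the following.

\begin{fact}\label{fact-cover}
Suppose that all slopes of $E$ exceed $a\in\QQ$. On a suitable finite cover of $C$, the bundle $E$ is a quotient of a sum of copies of a line bundle $L$ with $\delta(L)=a$.
\end{fact}

\subsection{Forms of small height} Let $V_j=H^0(\PP^n,\OO(j))$. Let $U\subset V_1$ be a subspace without base points on $C$, and put $\PP_U=\operatorname{Proj}(K\otimes\Sym U)$. We also write $x$ for the induced $K$-point of $\PP_U$. We identify a subspace $\fb\subset\Sym^jU\otimes K$ with a subbundle of $\Sym^jU\otimes\OO$, and define its \emph{height} by $h(\fb)=-\delta(\fb)$. If $\Gamma\subset\PP_U$ is reduced of pure dimension $s$, its \emph{height} is $h(\Gamma)=(H^{s+1}\cdot\overline\Gamma)/\deg\OO(1)$. Here $\overline\Gamma$ is its closure over $C$ and $H$ is the hyperplane class.

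Let $M_j(U)$ be the kernel of $\Sym^jU\otimes\OO\to\OO(j)$, and let $M_j=M_j(V_1)$. The quotient $M_j/M_j(U)$ is trivial.

\begin{notation}
Let $I^\theta_j(U)\subset M_j(U)$ be the largest subbundle whose slopes are all at least $-\theta$. Let $\Bs^\theta_j(U)\subset\PP_U$ be its base locus. Put $\Psi_j(\theta)=\psi_\theta(M_j^\vee)$.
\end{notation}

The spaces $I_j^\theta(U)$ form a homogeneous ideal, which grows with $U$ and with $\theta$. The annihilator of $I_j^\theta(U)$ is $(M_j(U)^\vee)^{>\theta}$. By Fact \ref{fact-psi}(2),
\begin{equation}\label{eq-basic}
0\le\Psi_j(\theta)\le\psi_\theta(M_j(U)^\vee)=j-h(I^\theta_j(U))-\theta\big(\codim I_j^\theta(U)-1\big),
\end{equation}
where the codimension is taken in $\Sym^jU\otimes K$.

The bundle $M_j^\vee$ is the quotient of $V_j^*\otimes\OO$ by the line spanned by evaluation at $x$, which we denote by $x^j$. Forms act on functionals by $(G\zeta)(G')=\zeta(GG')$, and this action descends to the bundles $M_j^\vee$. For a linear form $\lambda$ with $\lambda(x)\not\equiv0$, let
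$$E_j=\ker(\lambda:M_j^\vee\to M_{j-1}^\vee).$$
It has $\delta(E_j)=1$ and contains a trivial subsheaf of full rank, so $\psi_\theta(E_j)\le1$. Hence
\begin{equation}\label{eq-step}
\Psi_j(\theta)\le\Psi_{j-1}(\theta)+\psi_\theta(E_j)\le\Psi_{j-1}(\theta)+1.
\end{equation}

\subsection{Deformations} From now on $X=V(F)$ has degree $d\ge n+2$, the coefficients of $F$ are algebraically independent over $\QQ$, and $x:C\to X$ is the normalization of an integral curve. Put $\kappa=\delta(K_C)$.

Move the pair $(F,x(C))$ by a very general element of $\GL_{n+1}$. Its $\overline\QQ$-Zariski closure in $V_d\times\operatorname{Hilb}(\PP^n)$ is then invariant under $\GL_{n+1}$ and dominates $V_d$. Shrinking it and normalizing the universal curve, we obtain equivariant smooth maps
$$Y\to B\xrightarrow{\ F\ }V_d,\qquad x:Y\to\PP^n$$
defined over $\overline\QQ$. The curve $C$ is the fiber of $Y\to B$ over a point $b$ that is generic over $\overline\QQ$.

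We call a collection of linear forms, or of subspaces of $V_1$, \emph{generic} if it is generic over a countable algebraically closed field of definition of the data chosen before it. Two generic choices are conjugate under an automorphism of $\CC$, so they have the same numerical invariants. Moreover, $b$ remains generic over the field of definition of a generic choice. Hence for generic $U$ the bundles $I_j^\theta(U)$, and the bundles of forms vanishing on a component of $\Bs_j^\theta(U)$, extend to subbundles on an \'etale neighborhood of $C$ in $Y$. The extension of $I^\theta_j(U)$ is equivariant for the stabilizer of $U$.

Let $W$ be the kernel of $dx:T_Y|_C\to x^*T_{\PP^n}$. Then $\delta(W)=-(n+1+\kappa)$, and $W$ injects into the trivial bundle $T_bB\otimes\OO$. Differentiating $F(x)=0$ shows that $dF(W)\subset M_d$.

\begin{lemma}\label{lem-def}
\begin{enumerate}
\item For $\theta>0$ we have $\Psi_d(\theta)\ge\psi_\theta(W^\vee)+d-n-1-\kappa-n\theta$.
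\item Let $R\subset V_d^*\otimes\OO$ be the annihilator of $dF(W)$. Its image in $M_d^\vee$ has rank less than $n$ and $\delta\ge d-n-1-\kappa$. Every line subsheaf of $R$ has $\delta\le-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $S\subset W$ have corank $c$. The kernel of $dF|_S$ lies in a trivial bundle, so $\delta(dF(S))\ge\delta(S)$. Since $dF$ is surjective on $T_Y$, the annihilator of $dF(S)$ in $M_d^\vee$ has rank less than $c+n$ and $\delta\ge d+\delta(S)$. Taking for $S$ the annihilator of $(W^\vee)^{>\theta}$ gives (1). Taking $S=W$ gives the first claim of (2). Finally, the transpose of $dF$ embeds $R$ in $x^*\Omega_{\PP^n}\subset\OO(-1)^{n+1}$.
\end{proof}

\begin{notation}\label{not-const}
Fix a positive integer $A$ and put
$$m_0=20A+50,\quad m=1000m_0,\quad k=\lceil n^{1/20}\rceil,\quad J=(2m)^mk^5,$$
$$\mu=n^{-A-1},\qquad\theta_0=n^{-A-2}.$$
We assume that $n$ is large in terms of $A$. Implied constants depend only on $A$; for instance $J=O(n^{1/4})$. A \emph{block} is a generic subspace of $V_1$ of dimension $m+1$. We fix $q=\lfloor\frac{n+1}{m+1}\rfloor$ jointly generic blocks $U_1,\dots,U_q$ and a complement to their direct sum.
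\end{notation}

\section{Components of base loci}\label{sec-base}

We begin by showing that there are many forms of small height.

\begin{lemma}\label{lem-jac}
Let $U\subset V_1$ be generic of dimension at least $m_0$. The differentials at $x$ of the forms in $I_k^{\theta_0}(U)$ span a subspace of $U\otimes K$ of codimension less than $m_0$.
\end{lemma}
\begin{proof}
Let $U_0\subset U$ be generic of dimension $m_0$. The bundle $M_k(U_0)$ has $\delta=-k$ and rank $\binom{k+m_0-1}{m_0-1}-1\ge k/\theta_0$, so $I_k^{\theta_0}(U_0)\ne0$. Take the least $j$ with $I_j^{\theta_0}(U_0)\neq0$. If all partial derivatives of its members vanished at $x$, they would generate a nonzero subsheaf of $M_{j-1}(U_0)$ with slopes at least $-\theta_0$. So some member has a nonzero differential at $x$, and the same then holds in degree $k$. The span in the statement therefore meets $U_0\otimes K$ nontrivially for generic $U_0$, which proves the lemma.
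\end{proof}

The next lemma is a classical use of the B\'ezoutian.

\begin{lemma}\label{lem-bez}
Let $p$ be a $K$-point of $\PP^a$ that is an isolated common zero of forms $w_1,\dots,w_a$. There is a form $G$ of degree $r=\sum\deg w_i$ such that $G(p)\ne0$, and $G\in(w_1,\dots,w_a,\lambda)$ for every linear form $\lambda$ with $\lambda(p)\ne0$.
\end{lemma}
\begin{proof}
Use affine coordinates centered at $p$. Write $w_i(y)-w_i(z)=\sum_jw_{ij}(y,z)(y_j-z_j)$ with $\deg w_{ij}<\deg w_i$. Let $\Lambda$ be the local ring of $K[z]/(w)$ at $0$, and regard $\Delta=\det(w_{ij})$ as an element of $\Lambda[y]$. By Cramer's rule, $\Delta\cdot(\lambda(y)-\lambda(z))$ is a combination of the $w_i(y)$ whose terms have degree at most $r$ in $y$. Since $\lambda(z)$ is a unit of $\Lambda$, the polynomial $\Delta$ is such a combination of the $w_i(y)$ and $\lambda(y)$. By Wiebe's theorem \cite[\S2.3]{BH}, $\Delta(0,z)$ generates the socle of the complete intersection $\Lambda$, so it is nonzero. Apply to $\Delta$ a linear functional on $\Lambda$ that does not kill $\Delta(0,z)$, and homogenize.
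\end{proof}

\begin{lemma}\label{lem-isolated}
Suppose that $x$ is an isolated common zero in $\PP_U$ of $\dim\PP_U$ forms of the ideal $I^\theta(U)$, and that their degrees add up to $r$. Then $\psi_\theta(E_j)=0$ for general $\lambda\in U$ and all $j\ge r$. In particular, $\Psi_j(\theta)\le\Psi_{j-1}(\theta)$ for $j\ge r$, and $\Psi_j(\theta)<r$ for all $j$.
\end{lemma}
\begin{proof}
Take $G$ from Lemma \ref{lem-bez}. For general $\lambda$, the form $G$ is regular and $G(x)$ is a unit at every zero of $\lambda(x)$. Let $\tilde\zeta$ be a regular local lift to $V_j^*\otimes\OO$ of a section of $E_j^{>\theta}$. There is a unique rational function $c$ such that $\lambda$ kills $\zeta^\circ=\tilde\zeta+cx^j$, and $c$ has poles only at zeros of $\lambda(x)$. The functional $\zeta^\circ$ also annihilates $I_j^\theta(V_1)$, hence it annihilates $GV_{j-r}$. It follows that $c$ is regular. Thus $\zeta\mapsto\zeta^\circ$ embeds $E_j^{>\theta}$ in a trivial bundle, and $E_j^{>\theta}=0$. Now use \eqref{eq-step}.
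\end{proof}

In particular, if $U$ is a block and $x$ is isolated in $\Bs_J^\theta(U)$, then the lemma applies with $r=mJ$.

The first inequality below is a form of the interpolation estimate of Chardin and Philippon \cite{CP}. The second is its analogue for heights.

\begin{lemma}\label{lem-lower}
Let $I$ be a space of forms of degree $j_0$ on $\PP^a_K$, and let $l\ge r\ge aj_0$. Let $\Gamma$ be a union of $s$-dimensional irreducible components of the base locus of $I$. Let $\fb$ be a space of forms of degree $l$ that vanish on $\Gamma$, and suppose that $\fb$ contains the degree $l$ part of the ideal generated by $I$. Then
$$\codim\fb\ge\binom{l-r+s}{s}\deg\Gamma,\qquad h(\fb)\ge\binom{l-r+s+1}{s+1}h(\Gamma).$$
\end{lemma}
\begin{proof}
Let $\cA$ be the quotient by $\fb$ of the trivial bundle of forms of degree $l$. For a general complex linear form $\lambda$, let $\cA_j\subset\cA$ be the subsheaf generated by the multiples of $\lambda^{l-j}$. Each $\cA_j/\cA_{j-1}$ is globally generated, so its degree is at least the length of its torsion.

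Suppose that $s=0$. After a finite cover, $\Gamma$ consists of $K$-points $p_i$. Lemma \ref{lem-bez}, applied to $a$ general members of $I$, gives forms $G_i$ of degree $r$. Each $G_i$ vanishes at all points of $\Gamma$ except $p_i$, which proves the first inequality. For general $\lambda$, the zeros of the $\lambda(p_i)$ on $C$ are simple and distinct. At such a zero, $G_i$ is regular and $G_i(p_i)$ is a unit. Let $r\le j\le l$, and choose a linear form $\lambda'$ such that $\lambda'(p_i)$ is a unit there. The local section $\lambda^{l-j}\lambda'^{\,j-r}G_i$ of $\cA_j$ lies generically in $\cA_{j-1}$. It is not a section of $\cA_{j-1}$, because its value at $p_i$ vanishes only to order $l-j$. So $\cA_j/\cA_{j-1}$ has torsion at each of these zeros, and $h(\fb)\ge(l-r+1)h(\Gamma)$.

Suppose that $s>0$. Modulo torsion, $\cA_j/\cA_{j-1}$ is the quotient of the forms of degree $j$ on $V(\lambda)$ by the restriction $\fb_j$ of $\{G:\lambda^{l-j}G\in\fb\}$. For $j\ge r$, the space $\fb_j$ satisfies the hypotheses for $\Gamma\cap V(\lambda)$, which has the same degree and height as $\Gamma$. Apply induction and sum over $j$.
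\end{proof}

\begin{lemma}\label{lem-upper}
Let $\Gamma\subset\PP^a_K$ be reduced of pure dimension $s\ge1$, and let $I_\Gamma$ be the space of forms of degree $k$ vanishing on it. Then $\codim I_\Gamma\le(k^s+s)\deg\Gamma$ and $h(I_\Gamma)\le k^{s+1}h(\Gamma)$.
\end{lemma}
\begin{proof}
Let $\cA$ be the quotient by $I_\Gamma$. The degree of a globally generated bundle is at least that of any subsheaf. After a finite cover, $\cA$ embeds in the sum of the corresponding bundles for the geometric components of $\Gamma$. So we may assume that $\Gamma$ is geometrically integral. Then $s$ general complex forms of degree $k$ span a trivial subbundle of $\cA$, and they cut $\Gamma$ in $k^s\deg\Gamma$ points $p_i$ of total height $k^sh(\Gamma)$. A general hyperplane section of an integral nondegenerate variety is nondegenerate. Hence, on a further cover, $\cA/\OO^s$ embeds in $\bigoplus p_i^*\OO(k)$. Compare ranks and degrees.
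\end{proof}

\section{Differentiation arguments}\label{sec-var}

In this section and the next we assume that $C$ violates the genus bound:
\begin{equation}\label{eq-bad}
\kappa<\min\{d-n-1-n^{-A},\ 0.49d\}.
\end{equation}
Let $I$ be a subbundle of a trivial bundle on $Y$ near $C$. The derivative $\nabla_vw$ of a section $w$ of $I$ along a tangent vector $v$, taken modulo $I$, is $\OO$-linear in both $v$ and $w$. It therefore makes sense on $C$ and on its finite covers.

\begin{proposition}\label{prop-notisolated}
If $U$ is a block, then $x$ is not an isolated point of $\Bs_J^{\mu/4}(U)$.
\end{proposition}
\begin{proof}
Suppose that it is, and put $\theta=\mu/4$ and $r=mJ$. By Lemma \ref{lem-isolated},
\begin{equation}\label{eq-reg}
\Psi_j(\theta)<r\ \text{ for all }j,\qquad\psi_\theta(E_j)=0\ \text{ for }j\ge r.
\end{equation}
We will show that $\psi_\theta(W^\vee)$ is much larger than $r$. We pass to finite covers of $C$ without changing the notation, and we abbreviate $\psi_{\mu/2}$ to $\psi$.

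\medskip
\textbf{Step 1: A functional with many poles.} By \eqref{eq-bad}, Lemma \ref{lem-def}(2) and Fact \ref{fact-cover}, there is a nonzero map $\xi:L\to M_d^\vee$, with $\delta(L)=\mu$, that factors through the image of $R$.

Let $\fb\subset V_{2r}\otimes K$ consist of the forms that kill $\xi$ in $M_{d-2r}^\vee$, and let $\rho=\codim\fb$. The image of $V_{2r}\otimes L$ in $M_{d-2r}^\vee$ has rank $\rho$ and $\delta=h(\fb)+\rho\mu$. So $h(\fb)+\rho(\mu-\theta)<r$ by \eqref{eq-reg}. If $\fb$ were contained in $M_{2r}$, its annihilator in $M_{2r}^\vee$ would give $2r-h(\fb)-\rho\theta<r$. These two inequalities are incompatible. Hence some $G_0\in\fb$ has $G_0(x)\ne0$.

Consequently $\xi$ has a unique rational lift $\xi^\circ$ to $V_d^*\otimes\OO$ with $G_0\xi^\circ=0$. Let $D$ be its divisor of poles. Then $\xi^\circ$ embeds $L(-D)$ in $R$, so $\delta(D)\ge1$ by Lemma \ref{lem-def}(2).

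\medskip
\textbf{Step 2: Passing to low degree.} For $2r<j<d$, let $S_j\subset V_j^*\otimes\OO$ be the subbundle generically spanned by $V_{d-j}\xi^\circ$. It is killed by $G_0$, so it does not contain $x^j$ generically. Let $P_j\subset M_j^\vee$ be the sheaf of classes $\zeta$ of regular functionals $\tilde\zeta$ for which
$$\zeta^\circ:=\tilde\zeta+cx^j\in S_j\otimes K\quad\text{for some }c\in\OO(D).$$
The lift $\zeta^\circ$ depends only on $\zeta$. We have $V_{d-j}\xi\subset P_j$, and the polar part of $c$ identifies $P_j/S_j$ with $\OO(D)/\OO$. Thus $\delta(P_j)=\delta(D)+\delta(S_j)$.

Take $j=3r$. The image of $V_{d-j}\otimes L$ in $P_j$ has full rank $\rho'$ and is isomorphic to $S_{d-j}^\vee\otimes L$. Therefore $\delta(P_j)+\delta(P_{d-j})\ge\delta(D)+\rho'\mu$, and so $\psi(P_j)+\psi(P_{d-j})\ge\delta(D)$. Since $\lambda$ maps $P_i$ to $P_{i-1}$ with kernel in $E_i$, \eqref{eq-reg} gives $\psi(P_{d-j})\le\psi(P_j)$. We conclude that $P=P_{3r}$ satisfies
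$$\psi(P)\ge\delta(D)/2.$$

\medskip
\textbf{Step 3: The contribution of one block.} Let $U$ be one of $U_1,\dots,U_q$, and let $I=I_k^{\theta_0}(U)$. It is nonzero by Lemma \ref{lem-jac}. By Fact \ref{fact-cover}, we may assume that it is a quotient of copies of a line bundle $L'$ with $\delta(L')=-2\theta_0$.

For $0\le i\le k$, let $\fd_i\subset\OO_Y$ be the ideal generated by the values at $x$ of the partial derivatives of order $i$ of the local sections of $I$. By Euler's formula, $0=\fd_0\subset\fd_1\subset\dots\subset\fd_k=\OO_Y$. Since $b$ is generic, near $C$ each nonzero $\fd_i$ is the ideal of a divisor. For the same reason, the union of the supports of these divisors, over all $i$ and all $q$ blocks, is smooth and transverse to $C$. At each point where this union meets $C$, fix a local equation $t$ for it.

Let $P^i\subset P$ be defined by the condition that $c\,\fd_i$ be regular. Then $P^0=P$ and $P^k=S_{3r}$, so $\psi(P^k)=0$. Choose $i$ with
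$$\psi(P^i)-\psi(P^{i+1})\ge\delta(D)/2k,$$
and put $Q=(P^i)^{>\mu/2}$. For a partial derivative $\partial^\alpha$ of order $i$, the rule $(w,\zeta)\mapsto(\partial^\alpha w)\zeta^\circ$ defines a regular map from $I\otimes Q$ to a trivial bundle. Since $Q\otimes L'$ has positive slopes, this map vanishes:
\begin{equation}\label{eq-kill}
(\partial^\alpha w)\,\zeta^\circ=0\qquad(|\alpha|=i,\ w\in I,\ \zeta\in Q).
\end{equation}

Choose a general constant derivation $\partial$ in the variables of $U$ and a general map $w:L'\to I$. Then $\partial^{i+1}w(x)$ generates the pullback of $\fd_{i+1}$ at each point of $D$. Put $j=3r-k+i+1$, so that $2r<j\le3r$. For $G\in V_{j-1}$, $\zeta\in Q$ and $v\in W$, define
$$\Phi_G(\zeta)(v)=\zeta^\circ\big(G\,\partial^i\nabla_vw\big).$$
This is well defined by \eqref{eq-kill}.

To find its poles, we may assume by linearity that $w$ is a local section of $I$ on $Y$. Since $dx(v)=0$, the polar part is that of $c\,G(x)\,v(\partial^iw(x))$. This is regular where $\fd_i$ is zero or the unit ideal. Elsewhere $\fd_i=(t^\nu)$ and $\partial^iw(x)=t^\nu u$. As $ct^\nu$ is regular, only the term $\nu ct^{\nu-1}u\,G(x)\,v(t)$ can have a pole. Thus $\Phi_G$ is a map
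$$Q\otimes L'\longrightarrow\widehat W:=W^\vee+\OO(D)\,dt.$$
The sheaf $\widehat W$ is the same for all the blocks, and $\delta(\widehat W/W^\vee)\le\delta(D)$.

Choose general $\lambda_0,\lambda_1\in U$ and put $\ell=\lambda_0(x)\lambda_1-\lambda_1(x)\lambda_0$. The element $\ell\partial\in\mathfrak{gl}_{n+1}\otimes K$ fixes $x$, so it defines a rational section $v_U$ of $W$. By equivariance, $\nabla_{v_U}w\equiv\pm\ell\partial w$ modulo $I$. Using \eqref{eq-kill} again, we get
$$\Phi_G(\zeta)(v_U)=\pm\big((\partial^{i+1}w)\,\zeta\big)(G\ell).$$
For $0\le a<j$, let $Q_a\subset Q$ be the kernel of this expression for $G=\lambda_0^a\lambda_1^{j-1-a}$. Put $Q'=\bigcap Q_a$.

The $j$ forms $G\ell$ span $M_j(\langle\lambda_0,\lambda_1\rangle)$, whose annihilator in $M_j^\vee$ is trivial. So $\partial^{i+1}w$ maps $Q'\otimes L'$ to a trivial bundle, and therefore kills $(Q')^{>\mu/2}$. For $\zeta$ in this subsheaf, $(\partial^{i+1}w)\zeta^\circ$ is a multiple of $x^j$ lying in $S_j\otimes K$, so it is zero. Then $c\,\partial^{i+1}w(x)$ is regular, that is, $\zeta\in P^{i+1}$. Hence $\psi(Q')\le\psi(P^{i+1})$. By Fact \ref{fact-psi}(3), some $a$ satisfies
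\begin{equation}\label{eq-gain}
\psi(Q)-\psi(Q_a)\ge\delta(D)/6kr.
\end{equation}
Let $\Phi_U$ be the map $\Phi_G$ for this $a$.

\medskip
\textbf{Step 4: Adding the blocks.} If $U'\neq U$ is another of the $q$ blocks, the endomorphism defining $v_{U'}$ acts as zero on $U$. So $\nabla_{v_{U'}}w\in I$ and $\Phi_U(\zeta)(v_{U'})=0$. The kernel of
$$\sum_U\Phi_U:\ \bigoplus_UQ\otimes L'\longrightarrow\widehat W$$
is therefore contained in $\bigoplus_UQ_a\otimes L'$. Apply Fact \ref{fact-psi}(1) and (2) with the parameter $\mu/2-2\theta_0\ge\theta$. By \eqref{eq-gain},
$$\psi_\theta(W^\vee)\ge\Big(\frac q{6kr}-1\Big)\delta(D)\ge\frac q{6kr}-1.$$
The right side has order $n^{7/10}$. But Lemma \ref{lem-def}(1), \eqref{eq-bad} and \eqref{eq-reg} give $\psi_\theta(W^\vee)\le r+1=O(n^{1/4})$. This is a contradiction.
\end{proof}

When the base locus has a component of small height, each block contributes almost its full dimension.

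\begin{proposition}\label{prop-gain}
Let $U$ be a block, $l\ge k$ and $\theta,\tau\ge\theta_0$. Let $\Gamma$ be an irreducible component of $\Bs_l^\theta(U)$ through $x$, and let $I_\Gamma$ be the space of forms of degree $k$ vanishing on it. If
$$h(I_\Gamma)+\tau\codim I_\Gamma\le10^{-4},$$
then $\Psi_d(\tau)\ge0.505d$.
\end{proposition}
\begin{proof}
By conjugation, each of $U_1,\dots,U_q$ has such a component. Put $p=m+1-m_0$. For each block, Lemma \ref{lem-jac} and Fact \ref{fact-cover} provide, on a finite cover, $p$ maps $w:L'\to I_k^{\theta_0}(U)\subset I_\Gamma$ with $\delta(L')=-2\theta_0$ and with independent differentials at $x$. Each $w$ defines a map
$$T_Y|_C\to\big((\Sym^kU\otimes\OO)/I_\Gamma\big)\otimes L'^{-1},\qquad v\mapsto\nabla_vw.$$
Let $T$ be the direct sum of the $pq$ targets, and let $N$ be the kernel of $T_Y|_C\to T$. We have $\delta(T)+\tau\rk T\le3\cdot10^{-4}(n+1)$. Since $T$ is nef, $\delta(N)\ge-\kappa-\delta(T)$.

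Differentiating $w(x)=0$ shows that $dx(N)$ is killed by the differentials of all the $w$. These are independent, so $dx(N)$ has rank at most $n-pq$. The bundle $x^*T_{\PP^n}(-1)$ is globally generated with $\delta=1$, hence $\delta(dx(N))\le n-pq+1$. Thus $N\cap W$ has corank at most $\rk T$ in $W$, and
$$\delta(N\cap W)-\delta(W)\ge pq-\delta(T).$$
Its annihilator shows that $\psi_\tau(W^\vee)\ge pq-3\cdot10^{-4}(n+1)$. Now $pq\ge0.999n-O(1)$ and $\tau\le10^{-4}$. Lemma \ref{lem-def}(1) and \eqref{eq-bad} give $\Psi_d(\tau)\ge d-\kappa-0.002n\ge0.505d$.
\end{proof}

\section{Understanding the base locus}\label{sec-curve}

We continue to assume \eqref{eq-bad}. We first choose $\theta$ so that the base locus is a curve near $x$.

\begin{proposition}\label{prop-curve}
There is a $\theta$ with $\mu/4k^2\le\theta<1$ such that $\Psi_d(\theta)\ge0.505d$ and, for a block $U$, the locus $\Bs_J^\theta(U)$ has dimension $1$ at $x$.
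\end{proposition}
\begin{proof}
For $\theta\ge1$ we have $I_1^\theta(U)=M_1(U)$, so $x$ is isolated in $\Bs_J^\theta(U)$. By Proposition \ref{prop-notisolated}, there is a $\theta_*\in[\mu/4,1)$ such that $x$ is isolated for $2\theta_*$ but not for $\theta_*$.

Let $\theta$ be either $\theta_*$ or $\theta_*/k^2$, and put $l_i=(2m)^ik^5$ for $0\le i\le m$. The dimensions at $x$ of the loci $\Bs_{l_i}^\theta(U)$ are nonincreasing and lie between $1$ and $m$. So two consecutive loci have the same dimension $s$ at $x$, and they share an $s$-dimensional component $\Gamma$ through $x$. Apply Lemma \ref{lem-lower} with $l=l_{i+1}$, $r=l/2$ and $\fb=I_l^\theta(U)$. Together with \eqref{eq-basic}, it gives $h(\Gamma)=O(l^{-s})$ and $\deg\Gamma=O(l^{1-s}/\theta)$. By Lemma \ref{lem-upper},
\begin{equation}\label{eq-small}
h(I_\Gamma)=O(k^{1-4s}),\qquad\codim I_\Gamma=O(k^{5-4s}/\theta).
\end{equation}

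If $s\ge2$, then Proposition \ref{prop-gain} applies with $\tau=2\theta_*$. This is impossible, since $\Psi_d(2\theta_*)<mJ$ by Lemma \ref{lem-isolated}. So $s=1$ for both values of $\theta$, and both loci $\Bs_J^\theta(U)$ have dimension $1$ at $x$. By \eqref{eq-small} for $\theta_*$, Proposition \ref{prop-gain} applies with $\tau=\theta_*/k^2$. This value has the required properties.
\end{proof}

Fix this $\theta$ and a block $U$. Let $U'$ be the span of $U$ and four generic linear forms. Let $l$ be the largest integer at most $d$ such that $x$ is not isolated in $\Bs_l^\theta(U')$. It does not depend on the generic choice of $U'$.

By Lemma \ref{lem-jac}, the scheme defined by $I_J^\theta(U')$ has a tangent space of dimension less than $m_0$ at $x$. Since $U$ is generic in $U'$, the projection to $\PP_U$ is a closed immersion on the formal germ of this scheme at $x$. The same holds for the span of $U$ and one generic form. In particular, $\Bs_J^\theta(U')$ has dimension at most $1$ at $x$.

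If $l<d$, then $x$ is an isolated common zero of $m+3$ general members of $I_J^\theta(U')$ and one general member of $I_{l+1}^\theta(U')$. By Lemma \ref{lem-isolated}, \eqref{eq-step} and \eqref{eq-basic},
\begin{equation}\label{eq-l}
0.505d\le\Psi_d(\theta)\le\Psi_l(\theta)+O(J)\le l-h(I_l^\theta(U'))+O(J).
\end{equation}
This also holds when $l=d$. In particular $l\ge d/2$.

\begin{lemma}\label{lem-lift}
There is an irreducible curve $\Gamma\subset\PP^n_K$ through $x$ whose projection to $\PP_{U'}$ lies in $\Bs_l^\theta(U')$ whenever the four forms are generic with respect to $\Gamma$.
\end{lemma}
\begin{proof}
Let $\Bbbk$ be a countable algebraically closed field of definition of $C$, $x$ and $U$. The curve $\Bs_J^\theta(U)$ has finitely many formal branches at $x$. Parameterize each of them over $\overline{\Bbbk(C)}$, as a linear map $\gamma:U\to\overline K[[t]]$ whose constant term is evaluation at $x$. By the closed immersion above, one of these maps $\gamma$ extends to a linear map on $U'$ that parameterizes an arc of $\Bs_l^\theta(U')$ centered at $x$. Every automorphism of $\CC$ over $\Bbbk$ extends to an automorphism of $\overline K$ fixing $\overline{\Bbbk(C)}$. So the same $\gamma$ extends for every generic $U'$.

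For a generic linear form $\ell$, the extension of $\gamma$ to an arc of $\Bs_J^\theta(U+\CC\ell)$ centered at $x$ is unique. This defines $\gamma(\ell)$. Using a $U'$ that contains a generic pair $\ell,\ell'$, we find
$$\gamma(a\ell+a'\ell'+u)=a\gamma(\ell)+a'\gamma(\ell')+\gamma(u)$$
for all $a,a'\in\CC$ and $u\in U$ such that the argument on the left is generic. Define a linear map $\gamma^+$ on $V_1$ by requiring it to agree with $\gamma$ on a generic basis. By induction on the number of terms, it agrees with $\gamma$ on generic linear combinations of this basis, and hence also on $U$. So $\gamma^+$ is an arc in $\PP^n$ whose projections to the generic spaces $\PP_{U'}$ lie on curves in $\Bs_l^\theta(U')$. Its Zariski closure over $K$ is the required curve.
\end{proof}

\begin{proposition}\label{prop-inX}
Put $r=(m+4)J$. The point $x$ lies on an integral curve $\Gamma_0\subset X_{\overline K}$ of degree $e\le n^{A+2}$ and geometric genus at most $re$, which imposes at least $(d-r)e$ conditions on forms of degree $d$.
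\end{proposition}
\begin{proof}
Take $\Gamma$ from Lemma \ref{lem-lift} and choose the four forms generic with respect to it. They have no common zero on the surface $\overline\Gamma$. So $\Gamma$ projects birationally onto a curve $\Gamma'\subset\PP_{U'}$ of the same degree and the same height $\sigma$. The curve $\Gamma'$ is a component of $\Bs_J^\theta(U')$. By Lemma \ref{lem-lower} and \eqref{eq-l},
$$0.505d\le(l-r)-\tfrac12\sigma(l-r)^2+O(J).$$
If $\sigma\ge1/d$, the right side is at most $d/2+O(J)$. Hence $\sigma<1/d$.

The irreducible surface $\overline\Gamma\subset C\times\PP^n$ contains the graph of $x$, and $F$ vanishes on this graph. If $F$ did not vanish on $\overline\Gamma$, intersecting its divisor with $H$ would give $1\le d\sigma$. Therefore $\Gamma\subset X_K$.

Let $\Gamma_0$ be a geometric component of $\Gamma$ through $x$. By Lemma \ref{lem-lower} and \eqref{eq-basic}, its degree satisfies $(l-r)e\le l/\theta+1$, so $e\le n^{A+2}$. By the case $s=0$ of Lemma \ref{lem-lower}, a general hyperplane section of $\Gamma'$ imposes independent conditions on forms of any degree at least $r$. Castelnuovo's argument, applied to the image of $\Gamma_0$, now gives the bounds on the genus and on the Hilbert function.
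\end{proof}

\section{Applications}\label{sec-app}

\begin{theorem}\label{thm-main}
For every positive integer $A$ there is an $n_0$ with the following property. Let $n\ge n_0$ and let $X\subset\PP^n$ be a very general hypersurface of degree $d\ge n+2$. Let $Z$ be the closure of the union of the curves $\Gamma\subset X$ with $\deg\Gamma\le n^{A+2}$ and $2g(\Gamma)-2\le\frac15\deg\Gamma$. Then $Z\ne X$, and every integral curve $C\subset X$ not contained in $Z$ satisfies
$$2g(C)-2\ \ge\ \min\{d-n-1-n^{-A},\ 0.49d\}\,\deg C.$$
If $d\ge n+n^{1/3}$, then $Z$ is the union of the rational curves on $X$. If $d\ge\frac{3n-1}{2}$, then $Z=Z_L$.
\end{theorem}
\begin{proof}
The curves that define $Z$ lie in finitely many families. None of these covers $X$, by \eqref{eq-adj}. So $Z\ne X$.

Suppose that $C$ violates the inequality. Let $\Gamma_0$ be the curve of Proposition \ref{prop-inX}, let $\nu$ be the map from its normalization to $\PP^n$, and let $g$ be its geometric genus. Let $N$ be the normal sheaf of $\nu$ modulo torsion. Since the coefficients of $F$ are algebraically independent, $\nu$ deforms with $F$ in every direction. So the image of $dF:H^0(N)\to H^0(\nu^*\OO(d))$ contains the restriction of $V_d$, and $h^0(N)\ge(d-r)e$.

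A general projection to $\PP^2$ exhibits $N$ as an extension of a subsheaf of $\omega\otimes\nu^*\OO(3)$ by $\nu^*\OO(1)^{n-2}$. Hence $h^0(N)\le(n-2)h^0(\nu^*\OO(1))+3e+g-1$. Since $g\le re$, we obtain
\begin{equation}\label{eq-h0}
h^0(\nu^*\OO(1))\ge\frac{d-2r-3}{n-2}\,e\ge0.9e.
\end{equation}
If $\nu^*\OO(1)$ were special, Clifford's theorem would give $e\le2$, which is impossible. So Riemann--Roch gives $2g-2\le e/5$. Specializing $\Gamma_0$ at a general point of $C$, we conclude that $C\subset Z$.

Recall that $r=O(n^{1/4})$. If $d\ge n+n^{1/3}$, the first inequality in \eqref{eq-h0} gives $h^0(\nu^*\OO(1))>e$, so $g=0$. Every curve that violates the genus bound then lies in the union of the rational curves of degree at most $n^{A+2}$, which is closed. This applies to the curves that define $Z$ and to all rational curves. Hence $Z$ is the union of the rational curves.

If $d\ge\frac{3n-1}{2}$, then \eqref{eq-h0} and $h^0(\nu^*\OO(1))=e+1$ give $e\le2$. Smooth conics depend on $3n-1$ parameters and impose $2d+1\ge3n$ conditions, so $X$ contains none. Thus $e=1$ and $Z=Z_L$.
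\end{proof}

\begin{corollary}\label{cor-vojta}
Let $n\ge n_0$ and $n+2\le d\le1.96n$. Every integral curve $C\not\subset Z$ satisfies $2g(C)-2\ge(1-n^{-A})K_X\cdot C$. If moreover $\deg C<n^A$, then $2g(C)-2\ge K_X\cdot C$.
\end{corollary}
\begin{proof}
In this range $d-n-1\le0.49d$, so $2g(C)-2\ge K_X\cdot C-n^{-A}\deg C$. The first claim follows because $\deg C\le K_X\cdot C$. The second follows because $2g(C)-2-K_X\cdot C$ is an integer.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Abe} T. Abe, Subvarieties of geometric genus zero of a very general hypersurface, \emph{Algebr. Geom.} 10 (2023).

\bibitem{ACG} P. Autissier, A. Chambert-Loir and C. Gasbarri, On the canonical degrees of curves in varieties of general type, \emph{Geom. Funct. Anal.} 22 (2012).

\bibitem{BP} I. Biswas and A. J. Parameswaran, A criterion for virtual global generation, \emph{Ann. Sc. Norm. Super. Pisa} (5) 5 (2006).

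\bibitem{BH} W. Bruns and J. Herzog, \emph{Cohen--Macaulay rings}, Cambridge University Press, 1993.

\bibitem{CF} F. Campana and H. Flenner, A characterization of ample vector bundles on a curve, \emph{Math. Ann.} 287 (1990).

\bibitem{CP} M. Chardin and P. Philippon, R\'egularit\'e et interpolation, \emph{J. Algebraic Geom.} 8 (1999).

\bibitem{Clemens} H. Clemens, Curves on generic hypersurfaces, \emph{Ann. Sci. \'Ecole Norm. Sup.} 19 (1986).

\bibitem{ClemensRan} H. Clemens and Z. Ran, Twisted genus bounds for subvarieties of generic hypersurfaces, \emph{Amer. J. Math.} 126 (2004).

\bibitem{CR} I. Coskun and E. Riedl, Clustered families and applications to Lang-type conjectures, arXiv:2010.11301.

\bibitem{Ein} L. Ein, Subvarieties of generic complete intersections, \emph{Invent. Math.} 94 (1988).

\bibitem{GHX1} B. Guo, L. Hou and S.-Y. Xie, Kobayashi hyperbolicity conjecture, arXiv:2612.13488.

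\bibitem{GHX2} B. Guo, L. Hou and S.-Y. Xie, Entire curves on surfaces of log general type, arXiv:2612.24584.

\bibitem{Hartshorne} R. Hartshorne, Ample vector bundles on curves, \emph{Nagoya Math. J.} 43 (1971).

\bibitem{LZ} S. Lou and J. Zhao, Algebraic hyperbolicity of very general hypersurfaces in projective spaces, arXiv:2609.15628.

\bibitem{Pacienza} G. Pacienza, Subvarieties of general type on a general projective hypersurface, \emph{Trans. Amer. Math. Soc.} 356 (2004).

\bibitem{Voisin} C. Voisin, On a conjecture of Clemens on rational curves on hypersurfaces, \emph{J. Differential Geom.} 44 (1996); correction, 49 (1998).

\bibitem{Vojta} P. Vojta, \emph{Diophantine approximations and value distribution theory}, Lecture Notes in Math. 1239, Springer, 1987.

\end{thebibliography}

\end{document}
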